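# The iteration complexity of fictitious play

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fictitious play reaches an $\varepsilon$-equilibrium of every $n\times n$ zero-sum game with bounded payoffs within $n^{O(\varepsilon^{-2/3})}$ rounds, however ties are broken. The best previous bound is exponential in $n$. We prove a matching lower bound of $n^{\Omega(\varepsilon^{-2/3})}$ rounds, with no ties after the first round. For a fixed $m\times n$ game, we improve Shapiro's 1958 rate $O(t^{-1/(m+n-2)})$ to the optimal rate $O(t^{-1/\min(m,n)})$. Both upper bounds extend to zero-sum polymatrix games.

## 1. Introduction

Let $A\in[-1,1]^{m\times n}$. In round $t=0,1,\dots$ of *fictitious play* [1], the players choose
$$i_t\in\arg\max_i\sum_{u<t}A_{ij_u},\qquad j_t\in\arg\min_j\sum_{u<t}A_{i_uj}.$$
If $x_t,y_t$ are the empirical strategies after $t$ rounds, the duality gap is
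$$\operatorname{gap}(t)=\max_i(Ay_t)_i-\min_j(A^\top x_t)_j .$$

Faizal, Ozdaglar and Wainwright [2] study how many rounds best-response learning needs to reach equilibrium. For smoothed best responses in zero-sum polymatrix games with full information, they obtain $\widetilde O(\varepsilon^{-2})$ rounds. Their bounds diverge as the smoothing is removed. We treat the unsmoothed dynamics, which is fictitious play.

### Previous results

Robinson [3] proved convergence, and Ewerhart and Valkanova [4] extended this to polymatrix games. Shapiro [5] obtained the rate $O(t^{-1/(m+n-2)})$. To our knowledge this has remained the best general upper bound (see [9]). It is uninformative until $t$ is exponential in $m+n$.

Karlin [6] conjectured the rate $O(t^{-1/2})$. There are three counterexamples.

- Daskalakis and Pan [7] showed that on the $n\times n$ identity matrix, adversarial tie-breaking gives gap $\Theta(t^{-1/n})$ for infinitely many $t$.
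- Wang [8] obtained $\Theta(t^{-1/3})$ with no ties after the first round.
- Abernethy, Lazarsfeld and Wibisono [9] obtained $\Theta(t^{-1/k})$ for every $k\ge 2$, also without ties, using $(k+1)^2-5$ actions.

The constants in these lower bounds depend on the game. They leave open whether reaching a fixed accuracy takes polynomially or exponentially many rounds in the size of the game.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for every $A\in[-1,1]^{m\times n}$, every tie-breaking rule and every $t\ge2$,
$$\operatorname{gap}(t)\le C\left(\frac{\log (mn)}{\log t}\right)^{3/2}.$$

**Theorem 2.** There are absolute constants $c,C>0$ with the following property. Let $0<\varepsilon\le c$ and $n\ge\varepsilon^{-C}$. There is a skew-symmetric game with at most $n$ actions and payoffs in $[-1,1]$ in which, after a prescribed common first action, best responses are unique and $\operatorname{gap}(t)\ge\varepsilon$ for all
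$$1\le t\le n^{c\,\varepsilon^{-2/3}}.$$

In this range, the worst-case iteration complexity of fictitious play is therefore
$$n^{\Theta(\varepsilon^{-2/3})},$$
with or without ties. Thus fictitious play is a polynomial-time approximation scheme, but it admits no bound of the form $f(\varepsilon)\operatorname{poly}(n)$.

The next theorem determines the worst-case exponent when the game is fixed and $t\to\infty$.

**Theorem 3.** Let $r$ be the rank of $A$ after its rows and columns are centered. For every tie-breaking rule,
$$\operatorname{gap}(t)\le C_A\,t^{-1/(r+1)}\le C_A\,t^{-1/\min(m,n)} .$$

The exponent $1/\min(m,n)$ is optimal for all $m,n\ge2$: duplicate rows or columns in the example of [7]. The constant $C_A$ depends on the game. We do not settle the question in [9] of whether a single game without ties can have asymptotic rate $t^{-\Theta(1/n)}$.

**Polymatrix games.** Consider a zero-sum polymatrix game with $n_i$ actions for player $i$ and edge matrices $R^{ij}$. The same proofs bound the Nash gap of [2] by
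$$C\Big(\sum_{i,j}\max|R^{ij}|\Big)\left(\frac{\sum_i\log n_i}{\log t}\right)^{3/2}
\quad\text{and by}\quad C_R\,t^{-1/(1+\lfloor D/2\rfloor)},$$
where $D=\sum_i(n_i-1)$.

## 2. Reduction to a skew-symmetric matrix

Let $S$ be a skew-symmetric matrix indexed by a finite set $\mathcal A$. A *run* starts from any $U_0\in\mathbb R^{\mathcal A}$ and satisfies
$$a_t\in\arg\max_aU_t(a),\qquad U_{t+1}=U_t+S(\cdot,a_t).$$
Put $H_t=\max_a U_t(a)$. Since $S(a_t,a_t)=0$, the sequence $H_t$ is nondecreasing.

Write $\mathbf e_a$ for a unit vector and $\mu_I$ for the empirical distribution of the actions in a time interval $I$. Skew-symmetry gives
$$\langle\mu_{[s,t)},\,U_t-U_s\rangle=0. \tag{1}$$

For a zero-sum polymatrix game with block matrix $R$, let $\mathcal A$ be the set of pure profiles. View each profile as a concatenation of unit vectors, and set $S(a,a')=a^\top Ra'$. The zero-sum condition says that $\pi^\top R\pi=0$ for every mixed profile $\pi$. Applied to $a$, $a'$ and $(a+a')/2$, it shows that $S$ is skew-symmetric.

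Fictitious play is then exactly a run with $U_0=0$, and its Nash gap is $H_t/t$. For two players,
$$S((i,j),(i',j'))=A_{ij'}-A_{i'j},$$
and the Nash gap is the duality gap.

## 3. Proof of Theorem 1

Normalize $|S(a,a')|\le1$ and let $n=|\mathcal A|\ge2$. We show that every run satisfies
$$H_t-H_0\le Ct\,(\log n/\log t)^{3/2}.$$
In this section $C$ denotes absolute constants.

The idea is to spread the entropy of play, which is at most $\log n$, over the $\log t$ time scales. At a scale carrying entropy $Z$, the actions not played recently have mass $O(Z)$. They fall behind at speed $O(\sqrt Z)$. By (1), the product of these two quantities bounds the growth of $H$.

For an interval $J$ of even length with halves $J',J''$, define
$$\mathcal I(J)=\operatorname{Ent}(\mu_J)-\tfrac12\operatorname{Ent}(\mu_{J'})-\tfrac12\operatorname{Ent}(\mu_{J''}).$$
This is the average of $\mathrm{KL}(\mu_{J'}\|\mu_J)$ and $\mathrm{KL}(\mu_{J''}\|\mu_J)$. The Pinsker and Hellinger inequalities give, for either half $J'$,
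$$\|\mu_{J'}-\mu_J\|_1\le2\sqrt{\mathcal I(J)},\qquad
\|\sqrt{\mu_{J'}}-\sqrt{\mu_J}\|_2\le\sqrt{2\mathcal I(J)}. \tag{2}$$

Given $t$, put $J_{i,m}=[t-m2^i,\,t-(m-1)2^i)$ and
$$Z_l(t)=\sum_{i=1}^{l}\sum_{m=1}^{2^{l-i}}m^{-3/2}\,2^{-(l-i)/4}\,\mathcal I(J_{i,m}).$$

**Lemma 4.** If $l\ge2$, $L=2^{l-2}$ and $t\ge4L$, then
$$H_{t-L}-H_{t-2L}\le CL\,Z_l(t)^{3/2}.$$

*Proof.* Write $Z=Z_l(t)$ and $\nu_q=\mu_{J_{q,1}}$. By definition,
$$\sqrt{\mathcal I(J_{i,m})}\le m^{3/4}2^{(l-i)/8}\sqrt Z. \tag{3}$$

*Step 1: averages fluctuate little.* We claim that for $q\le l$ and $1\le r\le2^q$,
$$r\,\|\mu_{[t-r,t)}-\nu_q\|_1\le C2^q\,2^{(l-q)/8}\sqrt Z. \tag{4}$$
Expand $u\mapsto\mathbf e_{a_u}-\nu_q$ on $J_{q,1}$ in the Haar system. The term for $J=J_{i,m}$ equals $\mu_{J'}-\mu_J$ on each half $J'$ of $J$, and it sums to zero over $J$.

When we sum over $[t-r,t)$, at most one interval of each scale $i$ contributes. It has $m\le2^{q-i}$. By (2) and (3), its contribution has norm at most
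$$2^i\,2^{3(q-i)/4}\,2^{(l-i)/8}\sqrt Z=2^q\,2^{(l-q)/8}\,2^{-(q-i)/8}\sqrt Z.$$
Summing over $i\le q$ proves (4).

*Step 2: few actions are absent for long.* Let $\mu=\nu_{l-1}=\mu_{[t-2L,t)}$. For $a$ in its support, let $t-r(a)$ be the last time before $t$ at which $a$ was played. For $0\le q\le l-2$, put
$$F_q=\{a:2^q<r(a)\le2^{q+1}\}.$$
Since $\nu_q(F_q)=0$, (2) and (3) give
$$\sqrt{\mu(F_q)}\le\sum_{i=q+1}^{l-1}\|\sqrt{\nu_i}-\sqrt{\nu_{i-1}}\|_2\le C2^{(l-q)/8}\sqrt Z. \tag{5}$$

*Step 3: absent actions fall behind slowly.* For $a\in F_q$ and $r=r(a)$,
$$U_t(a)-2U_{t-r}(a)+U_{t-2r}(a)=2r\,\big[S(\mu_{[t-r,t)}-\mu_{[t-2r,t)})\big](a).$$
Bound the right side using (4) at scale $q+2$. Since $U_{t-r}(a)=H_{t-r}\ge U_{t-2r}(a)$, we get
$$U_t(a)\ge H_{t-r(a)}-C2^q\,2^{(l-q)/8}\sqrt Z .$$
If $r(a)=1$, then $U_t(a)=H_{t-1}$ exactly.

Now use (1), (5) and $U_{t-2L}\le H_{t-2L}$:
$$\sum_a\mu(a)\big(H_{t-r(a)}-H_{t-2L}\big)\le CZ^{3/2}\sum_{q\le l-2}2^q\,2^{3(l-q)/8}\le CLZ^{3/2}.$$
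Every term on the left is nonnegative, and the actions with $r(a)\le L$ have $\mu$-mass at least $1/2$. The lemma follows. ∎

Let $\gamma_j$ be the supremum of $(H_{2^j}-H_0)/2^j$ over all runs. Every tail of a run is a run, so $\gamma_j$ is nonincreasing. Also $\gamma_j\le1$.

Fix $j\ge16$, put $T=2^{2j}$, and take any run. For the purpose of defining $Z_l(t)$, extend $a_0,\dots,a_{T-1}$ periodically. Let $h_i$ be the average entropy of the windows of length $2^i$.

The average of $\mathcal I(J_{i,m})$ over $t\bmod T$ is $h_i-h_{i-1}$. These differences are nonnegative and sum to at most $\log n$. Hence $\sum_{l\le 2j}\mathbb E_tZ_l(t)\le C\log n$, and some $l\in[j+2,2j-4]$ satisfies
$$\mathbb E_tZ_l(t)\le C(\log n)/j .$$

Put $L=2^{l-2}$, so that $2^j\le L\le T/64$. Let $g(t)=(H_{t-L}-H_{t-2L})/L$. Then $g(t)\le\gamma_j$, so Lemma 4 gives
$$g(t)\le\gamma_j^{1/3}g(t)^{2/3}\le C\gamma_j^{1/3}Z_l(t)\qquad(4L\le t\le T).$$
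By telescoping and monotonicity,
$$\sum_{t=4L}^Tg(t)\ge H_{T-2L}-H_{3L}\ge H_T-H_0-5L\gamma_j.$$
Combining these bounds and applying Young's inequality,
$$\gamma_{2j}\le\frac{\gamma_j}8+C\gamma_j^{1/3}\frac{\log n}j\le\frac{\gamma_j}4+C\Big(\frac{\log n}j\Big)^{3/2}.$$

Since $1/4<2^{-3/2}$, iteration gives $\gamma_j\le C(\log n/j)^{3/2}$ when $j$ is a power of two. Monotonicity extends this to all $j\ge1$. Taking $j=\lceil\log_2t\rceil$ proves Theorem 1. ∎

## 4. Proof of Theorem 2

Let $k\ge4$ be a power of $4$, and set
$$N=4k,\qquad\theta=\frac1{16\sqrt N},\qquad\eta=\frac\theta{8k}=\frac{k^{-3/2}}{256},\qquad P=N^5,\qquad R=256.$$

We construct a long run in which $H_t$ rises by exactly $\eta$ per round. The *deficits* $d_t=H_t\mathbf 1-U_t$ of such a run are characterized by
$$d_{t+1}=d_t+\eta\mathbf 1-S(\cdot,a_t),\qquad d_t\ge0,\qquad d_t(a_t)=0. \tag{6}$$

Sections 4.1–4.4 show how to multiply the length of such a run by $2^k$ while multiplying the number of actions by only $14$. Section 4.5 removes ties. Section 4.6 starts the run from $U_0=0$.

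### 4.1 A binary counter

Let $V=\{0,\dots,k-1\}\times\mathbb Z_4$, so that $|V|=N$. Put $r_l(\tau)=\lfloor\tau/2^l\rfloor\bmod4$. Let $z_\tau\in\{0,1\}^V$ be the indicator of the $k$ points $(l,r_l(\tau))$.

On $\mathbb Z_4$, define
$$\alpha=(1,-1,1,-1)^\top,\qquad\beta=(1,1,-1,-1)^\top.$$
Let $\Omega(r+1,r)=1$ and $\Omega(r,r+1)=-1$, with all other entries zero.

Let $M$ be the skew-symmetric matrix on $V$ whose nonzero $4\times4$ blocks are
$$M_{l,l}=2\Omega,\qquad M_{l,l-1}=\alpha\beta^\top,\qquad M_{l,l+1}=-\beta\alpha^\top .$$
Let $\Sigma$ have the single nonzero block $\Sigma_{0,0}=\alpha\alpha^\top$, and put $G=M-\Sigma$. Let $b\in\mathbb R^V$ equal $\beta$ on level $k-1$ and zero elsewhere.

Each row of $G$ has $\ell_1$-norm at most $12$. For $0\le\tau<2^k$ we have $\|G^\top z_\tau\|_\infty\le4$ and $b\cdot z_\tau=1$.

**Lemma 5.** There are nonnegative vectors $f_\tau,f'_\tau$ such that, for $0\le\tau<2^k$,
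$$f_{\tau+1}=f_\tau+b+G^\top z_\tau,\qquad f'_{\tau+1}=f'_\tau+b-Gz_\tau,$$
and both $f_{\tau+1}$ and $f'_\tau$ vanish on the support of $z_\tau$.

*Proof.* We have $\beta(r_l)=\alpha(r_{l+1})$, and $\beta(r_{k-1})=1$ in the given range. Therefore $-(b+G^\top z_\tau)(l,r)=K(r,r_l(\tau))$, where
$$K=2\Omega+\alpha\alpha^\top-\beta\beta^\top=
\begin{pmatrix}0&-4&2&2\\0&0&-2&2\\2&2&0&-4\\-2&2&0&0\end{pmatrix}.$$
Read cyclically from the diagonal, each row has partial sums $(0,-4,-2,0)$ or $(0,-2,0,0)$.

Take the solution of $f_{\tau+1}(l,r)=f_\tau(l,r)-K(r,r_l(\tau))$ that vanishes at $\tau=r2^l$. It is periodic and nonnegative. It vanishes at both $\tau$ and $\tau+1$ whenever $r_l(\tau)=r$.

Finally, put $f'_\tau(l,r)=f_\tau(l,r)+2\cdot1[\,l=0\text{ and }\tau-r\text{ is odd}\,]$. The added term has increment $2\Sigma z_\tau$, and $G^\top+2\Sigma=-G$. ∎

### 4.2 Two families of sign vectors

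The next lemma lets us transmit $z_\tau$ with amplitude $\theta\asymp k^{-1/2}$, whereas playing the distribution $z_\tau/k$ gives amplitude only $1/k$. It is a Kashin-type representation [10], built from the standard four-wise independent family.

**Lemma 6.** There are families $\Phi,\Psi$, each consisting of $N^2$ vectors in $\{\pm1\}^V$, with these properties.

1. $|\phi\cdot\psi|\le4\sqrt N$ for all $\phi\in\Phi$ and $\psi\in\Psi$.
2. For each integer vector $w$ with $\|w\|_\infty\le4$, one can compute in time $\operatorname{poly}(N)$ coefficients $c_\phi\in[-1,1]\cap N^{-3}\mathbb Z$ with $\mathbb E_{\phi\in\Phi}[c_\phi\phi]=\theta w$. The same holds for $\Psi$.

*Proof.* Identify $V$ with the field $\mathbb F_N$. For $\zeta,\zeta'\in\mathbb F_N$, take
$$\phi(v)=(-1)^{\operatorname{Tr}(\zeta v+\zeta'v^3)},\qquad\psi(v)=(-1)^{\operatorname{Tr}(\zeta v+\zeta'v^3+v^5)}.$$
Weil's bound [11, Theorem 5.38] states that $|\sum_v(-1)^{\operatorname{Tr}q(v)}|\le(\deg q-1)\sqrt N$ for every polynomial $q$ of odd degree. This proves the first property.

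We have $\mathbb E[\phi\phi^\top]=I$. The moment $\mathbb E[\phi(v_1)\cdots\phi(v_4)]$ vanishes unless $\sum v_i=\sum v_i^3=0$. When $\sum v_i=0$,
$$\textstyle\sum v_i^3=(v_1+v_2)(v_1+v_3)(v_2+v_3),$$
so the moment vanishes unless the $v_i$ pair up. Hence $\mathbb E(\phi\cdot h)^4\le3\|h\|_2^4$. Hölder's inequality then gives $\mathbb E|\phi\cdot h|\ge\|h\|_2/\sqrt3$.

By comparison of support functions, the convex set $\{\mathbb E[c_\phi\phi]:|c_\phi|\le1/2\}$ contains the Euclidean ball of radius $1/4$. In particular it contains $\theta w$. Find such coefficients by linear programming, and round each to the nearest multiple of $1/N$.

The residual $\xi=\theta w-\mathbb E[c_\phi\phi]$ lies in $N^{-3}\mathbb Z^V$ and has $\|\xi\|_1\le1/2$. Adding $\xi\cdot\phi$ to each $c_\phi$ removes it exactly.

The family $\Psi$ is obtained from $\Phi$ by a fixed change of coordinate signs, so the same conclusion holds for it. ∎

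### 4.3 A game played in four phases

Take four disjoint *classes* of *letters*. The classes $X_0$ and $X_3$ are copies of $V$. The others are $X_1=\pm\Psi\cup\{0\}$ and $X_2=\pm\Phi\cup\{0\}$.

For $x\in X_0$, $\psi\in X_1$, $\phi\in X_2$ and $y\in X_3$, set
$$B(x,\phi)=(G\phi)_x-\theta b_x+4\eta,\qquad
B(y,\psi)=-\psi_y-\theta b_y+4\eta,\qquad
B(\phi,\psi)=\frac{\phi\cdot\psi}{k\theta}.$$
Extend $B$ skew-symmetrically, with all remaining entries zero. Then $|B|\le R$ entrywise, and $B$ vanishes within each class.

For each *phase* $0\le\sigma<4\cdot2^k$, we define a word $(x_{\sigma,\pi})_{0\le\pi<P}$ over $X_{\sigma\bmod4}$. Let $\lambda_\sigma$ be its empirical distribution, and put $\tau=\lfloor\sigma/4\rfloor$.

- In classes $0$ and $3$, the letter is $(l,r_l(\tau))$, where $l=\pi\bmod k$. Thus $\lambda_\sigma=z_\tau/k$.
- In class $2$, identify the indices $\pi$ with pairs $(\phi,j)\in\Phi\times\{1,\dots,N^3\}$. Apply Lemma 6 to $w=z_\tau$. The letter is $\operatorname{sgn}(c_\phi)\phi$ if $j\le N^3|c_\phi|$, and $0$ otherwise. The mean letter is $\theta z_\tau$.
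- In class $1$, do the same with $\Psi$ and $w=G^\top z_\tau$. The mean letter is $\theta G^\top z_\tau$.

For fixed $\pi$, the letter takes at most $4+3+3+4=14$ values as $\sigma$ varies.

**Lemma 7.** There are vectors $e_\sigma$ with $e_{\sigma+1}=e_\sigma+\eta\mathbf 1-B\lambda_\sigma$ such that, in every phase, $e_\sigma$ is nonnegative on $X_{\sigma\bmod4}$ and zero on the support of $\lambda_\sigma$.

*Proof.* Prescribe the values of each class at its own phases:
$$e_{4\tau}|_{X_0}=\theta f'_\tau,\qquad e_{4\tau+1}|_{X_1}=0,\qquad e_{4\tau+2}|_{X_2}=0,\qquad e_{4\tau+3}|_{X_3}=\theta f_{\tau+1}.$$
By Lemma 5, these have the required signs and zeros.

For consistency with the recursion, the payoff that a letter collects between consecutive own phases must be $4\eta$ minus its prescribed increment. The payoffs are as follows.

- A letter $x$ collects $\theta(Gz_\tau-b)_x+4\eta$ in phase $4\tau+2$.
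- A letter $y$ collects $-\theta(G^\top z_\tau+b)_y+4\eta$ in phase $4\tau+1$.
- A letter $\psi$ collects $-\psi\cdot z_\tau/k$ in phase $4\tau+2$, and $\psi\cdot z_\tau/k+\theta/k-4\eta$ in phase $4\tau+3$.
- A letter $\phi$ collects $-z_\tau^\top G\phi/k+\theta/k-4\eta$ in phase $4\tau$, and $z_\tau^\top G\phi/k$ in phase $4\tau+1$.

The first two agree with Lemma 5. The last two each total $4\eta$, because $\theta/k=8\eta$. ∎

### 4.4 Nesting

Let $Q$ be a multiple of $P$, to be fixed later. A *chain* consists of a skew-symmetric matrix $S$, actions $a_0,\dots,a_{T-1}$ with $Q\mid T$, and vectors $d_0,\dots,d_T$ satisfying (6), subject to three conditions.

- Each action $a$ is played at least once, and only at times in one residue class modulo $Q$. This class is its *position*.
- $d_t(a)>0$ unless $t\bmod Q$ is the position of $a$.
- $|S|\le7R$, and $\rho(a):=\frac1T\sum_{t<T}S(a,a_t)$ satisfies $|\rho(a)|\le R$.

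There is a chain of length $Q$. Take $a_t=t$ and $S(a,a')=2\eta\operatorname{sgn}(a-a')$. The deficits are $d_t(a)=\eta(a-t)$ for $t\le a$, and $d_t(a)=\eta(3(t-a)-2)$ for $t>a$.

**Lemma 8.** From a chain of length $T$ one obtains a chain of length $(4\cdot2^k-8)T$, whose actions are pairs of a letter and an old action.

*Proof.* Replace each phase $\sigma$ by a block of $T$ rounds. At time $\sigma T+u$, with $0\le u<T$, play $(x_{\sigma,\,u\bmod P},\,a_u)$.

For letters $x,x'$ of classes $c,c'\in\mathbb Z_4$, define
$$S'((x,a),(x',a'))=
\begin{cases}S(a,a'),&c=c',\\[2pt]
B(x,x')+5R\,\Omega(c,c')-1_{c'=c+1}\,\rho(a)+1_{c=c'+1}\,\rho(a'),&c\ne c'.\end{cases}$$
This matrix is skew-symmetric, and $|S'|\le7R$.

Fix $(x,a)$ and sum its payoffs over any four consecutive blocks. The terms other than $B$ contribute
$$T\rho(a)-T\rho(a)+\sum_{u<T}\rho(a_u)=0,$$
where the last sum vanishes by skew-symmetry. So the total payoff is the sum of $T(B\lambda_\sigma)(x)$ over the four phases.

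By Lemma 7, the recursion in (6) therefore has a solution satisfying
$$d'_{\sigma T+u}(x,a)=Te_\sigma(x)+d_u(a)\qquad(\sigma\equiv c \bmod 4,\ \ 0\le u\le T).$$
At these times the deficit is nonnegative. It vanishes when $(x,a)$ is played, and it is positive when the position is wrong.

Now consider a time strictly between two consecutive blocks of class $c$. Let $\Delta\le3T/2$ be its distance from the nearer one. The term $5R\Omega$ contributes
$$5R\min(\Delta,T)\ge\tfrac{10}3R\Delta$$
to the deficit. The rest of the deficit is nonnegative at both ends of this stretch, and it changes by at most $\eta+2R\le3R$ per round. Hence the deficit is positive.

Discard the first four and last four blocks, so that every remaining time is covered by one of these two cases. Delete the actions that are never played. The four-block calculation also gives $|\rho'|\le R$. ∎

Apply Lemma 8 a total of $p\ge1$ times to the initial chain. The resulting length is
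$$T=Q(4\cdot2^k-8)^p\ge2^{kp}.$$
The action at time $t$ is
$$(x_{\sigma_p,\pi},\dots,x_{\sigma_1,\pi},\ t\bmod Q),\qquad\pi=t\bmod P,$$
where the numbers $\sigma_i-4$ are the digits of $\lfloor t/Q\rfloor$ in base $4\cdot2^k-8$.

All $p$ letters share the same $\pi$, so there are at most $14^pQ$ actions. Each action is specified by its position and $4p$ *code bits*. The $4pP$ code bits for all values of $\pi$ can be computed from $\lfloor t/Q\rfloor$ in time $\operatorname{poly}(k,p)$, independently of $Q$.

### 4.5 Removing ties

We make an arbitrarily small perturbation of the payoffs compute the correct choice among tied actions. The computation uses Bennett's compute-and-erase pattern [12].

A *threshold circuit* with integer input $\nu$ is a sequence of gates
$$g_j(\nu)=1\Big[c_j+c'_j\nu+\sum_{i<j}c_{ji}\,g_i(\nu)>0\Big],\qquad 1\le j\le s,$$
where $c'_j,c_{ji}\in\mathbb Z$ and $c_j\in\mathbb Z+\frac12$.

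Such gates can extract the binary digits of a bounded nonnegative integer, starting from the top digit. They can also simulate Boolean gates. So there is a circuit of size $s=\operatorname{poly}(k,p)$ whose gates include all $4pP$ code bits for $\lfloor t/Q\rfloor=\lfloor\nu/4\rfloor$, throughout the range of the chain. Pad $s$ to a multiple of $P$, and fix $Q=4s$.

At time $t=\nu s+j-1$, with $1\le j\le s$, attach two more bits to the action:
$$\text{a write bit }\ g_j(\nu+1),\qquad\text{an erase bit }\ g_{s+1-j}(\nu-1).$$
The payoffs and deficits ignore these bits. We therefore still have a chain, now with at most $4\cdot14^pQ$ actions. The position determines $j$ and $\nu\bmod4$.

**Lemma 9.** There are a skew-symmetric matrix $E$ and a vector $o$ such that, for every $t<T$, the action $a_t$ uniquely maximizes
$$o(a)+\sum_{u<t}E(a,a_u)$$
among the actions with its position.

*Proof.* Define binary labels on the actions. For $i\le s$, let $\ell_{2i-1}(a)$ be the write bit if the position of $a$ writes gate $i$, and $0$ otherwise. Define $\ell_{2i}$ in the same way from the erase bit. The remaining labels are the code bits. An action is determined by its position and labels.

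For each gate $i$ and residue $c\in\mathbb Z_4$, define a *register*. It is the sum of the bits $g_i(\nu')$ with $\nu'\equiv c$ written so far, minus the sum of those erased so far. Count $g_i(-1)$ and $g_i(0)$ as written before time $0$. The register holds $g_i(\nu')$ from just after that bit is written through the round in which it is erased.

Gates are written in increasing order and erased in decreasing order. So when a gate is written or erased, the registers hold all earlier gates for the same input. Throughout $[\nu s,(\nu+1)s)$, they also hold every $g_i(\nu)$. Finally, given the position, $\nu$ is an affine function of $t=\sum_{u<t}1$.

It follows that each label has the form
$$\ell_m(a_t)=1\Big[o_m(a_t)+\sum_{u<t}w_m(a_t,a_u)>0\Big], \tag{7}$$
where the expression being tested is never zero. Here $o_m(a)$ depends only on the position of $a$. The weight $w_m(a,a')$ depends only on the two positions and on $\ell_1(a'),\dots,\ell_{m-1}(a')$.

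For small $\delta>0$, set
$$o(a)=\sum_m\delta^m\ell_m(a)o_m(a),\qquad
E(a,a')=\sum_m\delta^m\big[\ell_m(a)w_m(a,a')-\ell_m(a')w_m(a',a)\big].$$
Let $a\ne a_t$ have the same position as $a_t$, and let $m$ be the first label on which they differ. In the score of $a_t$ minus the score of $a$, all powers of $\delta$ below $\delta^m$ cancel.

The coefficient of $\delta^m$ is $\ell_m(a_t)-\ell_m(a)$ times the expression tested in (7), so it is positive. There are finitely many comparisons, so a sufficiently small $\delta$ works for all of them. ∎

### 4.6 Starting from zero

Begin with a new action $*$, played only at time $0$. As in [8, 9], this first action will supply the tie-breaking offsets. Define
$$t_1=1,\qquad m_j=1+\lfloor\eta t_j/(7R)\rfloor,\qquad t_{j+1}=t_j+m_j,$$
for as long as $t_j\le T$. This gives $O(\eta^{-1}\log T)$ stages, each with $m_j\le T$.

During $[t_j,t_{j+1})$, play a fresh copy of the first $m_j$ rounds of the chain. Copy $j$ contains only the actions used in those rounds. Deficits fall by at most $7R$ per round, so each of these actions satisfies
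$$d_0(a)\le7R(m_j-1)\le\eta t_j .$$

Let $\widehat S$ agree with $S$ within each copy. For $a$ in copy $j$, and $a'$ in an earlier copy or equal to $*$, set
$$\widehat S(a,a')=-\widehat S(a',a)=\eta-\frac{d_0(a)}{t_j}+\frac\eta2\Big(\frac1{t_j}-1_{a'=*}\Big)\in\Big[-\frac\eta2,\frac{3\eta}2\Big].$$

Let $D_t(a)$ be $\eta t$ minus the cumulative payoff of $a$ against the first $t$ actions of this sequence. For $a$ in copy $j$,
$$D_t(a)=\begin{cases}\dfrac t{t_j}\,d_0(a)+\dfrac\eta2\Big(1-\dfrac t{t_j}\Big),&1\le t\le t_j,\\[8pt] d_{t-t_j}(a),&t_j\le t\le t_{j+1}.\end{cases}$$
After time $t_{j+1}$, it increases by at least $\eta/2$ per round. Also $D_t(*)\ge\eta$ for $t\ge1$.

Thus at each time $t\in[t_j,t_{j+1})$, the largest cumulative payoff is $\eta t$, and the intended action attains it. Any other maximizer lies either in copy $j-1$, or in copy $j$ with the same position as the intended action.

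Define a skew-symmetric matrix $\widehat E$ that equals $E$ within each copy and zero between copies. For $a$ in copy $j$, put $\widehat E(a,*)=o(a)+\Lambda j$. By Lemma 9, for large $\Lambda$ the cumulative $\widehat E$-payoff breaks every tie strictly in favor of the intended action.

Hence, for sufficiently small $\delta'>0$, the intended action is the unique best response in $\widehat S+\delta'\widehat E$ at every time $1\le t\le T$. We may also assume that its cumulative payoff is at least $\eta t/2$, and that all entries are at most $8R$ in absolute value.

Take $A=(\widehat S+\delta'\widehat E)/(8R)$, and let both players start with $*$. By skew-symmetry they make the same choices, and
$$\operatorname{gap}(t)\ge\frac{\eta}{8R}=2^{-19}k^{-3/2}\qquad(1\le t\le2^{kp}).$$
The number of actions is $\operatorname{poly}(k,p)\,14^p\le k^{C_1}C_1^{\,p}$, for an absolute constant $C_1$.

Given small $\varepsilon$, let $k$ be the largest power of $4$ with $2^{-19}k^{-3/2}\ge\varepsilon$. Put $p=\lfloor\log n/(2\log C_1)\rfloor$. If $n\ge\varepsilon^{-C}$ with $C$ large enough, then $p\ge1$ and $k^{C_1}\le\sqrt n$. The game then has at most $n$ actions, and $2^{kp}\ge n^{c\varepsilon^{-2/3}}$. This proves Theorem 2. ∎

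## 5. Proof of Theorem 3

We refine Robinson's decomposition into time blocks [3], inducting on rank instead of on the number of actions. Normalize $|S|\le1$. In this section, constants may depend on $S$ but not on the run.

For a nonempty set $F\subseteq\mathcal A$, let $W_F$ be the space of vectors supported on $F$ whose coordinates sum to zero. The skew form $w^\top Sw'$ on $W_F$ has even rank, which we write as $2r(F)$. Let $N_F\subseteq W_F$ be the kernel of this form.

In a polymatrix game, the form depends only on the players' marginals, so $2r(\mathcal A)\le\sum_i(n_i-1)$. For two players it equals $\xi^\top A\zeta'-\xi'^\top A\zeta$, where the marginals $\xi,\xi',\zeta,\zeta'$ each sum to zero. So $r(\mathcal A)$ is the rank of the centered matrix, which is at most $\min(m,n)-1$. It therefore suffices to prove the following.

**Proposition 10.** If the first $T\ge1$ actions of a run lie in a set $F$ with $r(F)\le r$, then $H_T-H_0=O(T^{r/(r+1)})$.

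*Proof.* If $a$ is played during $[s,s')$, then
$$0\le H_t-U_t(a)\le2(s'-s)\qquad(s\le t\le s'). \tag{8}$$

We induct on $r$. For $r=0$, fix $a^\circ\in F$. The form vanishes on $W_F$, so $S(a,a')=S(a,a^\circ)-S(a',a^\circ)$ on $F$. The inequalities $H_{t+1}-H_t\le S(a_{t+1},a_t)$ for $t<T-1$ then telescope. Including the last round, $H_T-H_0\le3$.

Now let $r(F)=r\ge1$. Call $F'\subseteq F$ *full* if $r(F')=r$. In that case $W_{F'}$ maps onto the $2r$-dimensional space $W_F/N_F$. Hence
$$W_F=W_{F'}+N_F,\qquad N_{F'}\subseteq N_F. \tag{9}$$

For $w\in N_F$, the number $c(w)=w^\top S\mathbf e_a$ is the same for all $a\in F$. Therefore
$$\langle w,U_t\rangle=\langle w,U_0\rangle+c(w)\,t\qquad(0\le t\le T). \tag{10}$$
Call $F$ *balanced* if $c$ vanishes on $N_F$. The *type* of a time interval is the set of actions played in it.

*Case 1: $F$ is balanced.* Put $L=\lceil T^{r/(r+1)}\rceil$, and cut $[0,T)$ into $O(T/L)$ blocks of length at most $L$. By induction, the blocks whose type is not full increase $H$ by a total of
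$$O\big((T/L)\,L^{(r-1)/r}\big)=O(T^{r/(r+1)}).$$

Fix a full type $F'$ that occurs. Let $s$ be the start of the first block of this type, and $t$ the end of the last. By (8),
$$U_t(a)-U_s(a)=H_t-H_s+O(L)\qquad(a\in F').$$
This estimate extends to every $a'\in F$. Indeed, by (9) we can write $\mathbf e_{a'}-\mathbf e_a$ as a fixed vector of $W_{F'}$ plus a vector of $N_F$. The first has inner product $O(L)$ with $U_t-U_s$. The second has inner product zero, by (10).

Identity (1) now gives $H_t-H_s=O(L)$. Since $H$ is nondecreasing, all blocks of type $F'$ together contribute $O(L)$. There are boundedly many types, so this case is proved.

*Case 2: $F$ is arbitrary.* Call a subinterval of $[0,T)$ *bad* if its type is full and not balanced. For each such type $F'$, fix $w\in N_{F'}$ with $c(w)=1$. By (9) and (10), there is a number $t_{F'}$ such that $\langle w,U_t\rangle=t-t_{F'}$ throughout $[0,T]$.

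If $J$ has type $F'$, then (8) gives $|t-t_{F'}|=O(|J|)$ for $t\in J$. So there are only $O(1)$ bad dyadic intervals of each length. Singletons are not bad.

Partition $[0,T)$ into its maximal dyadic subintervals that are not bad. The parent of each piece is either bad or extends beyond $T$. Hence there are $O(1)$ pieces of each length. By Case 1 or the induction hypothesis, a piece of length $2^j$ contributes $O(2^{jr/(r+1)})$. Summing over $2^j\le T$ proves the proposition, and with it Theorem 3. ∎
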